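\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hd}{\dim_{\mathrm{H}}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\gr}{graph}
\DeclareMathOperator{\re}{Re}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Projections of tangents and the Hausdorff dimension \\ of the graphs of Weierstrass and Riemann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
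\maketitle

\begin{abstract}
We prove a general theorem which bounds from below the Hausdorff dimension of the graph and the image of a function in terms of its tangents. As the main application we settle the dimension conjecture for the Weierstrass function: the graph of $\sum_n \lambda^n\cos(2\pi b^nx+\theta_n)$ has Hausdorff dimension $2+\log\lambda/\log b$ for every real $b>1$, every $\lambda\in(1/b,1)$ and every choice of phases. This was known for integer $b$ with zero phases, and for almost all phases. As a second application we show that the graph of Riemann's function $\sum_n n^{-2}\sin(\pi n^2x)$ has Hausdorff dimension $5/4$, and that the planar curve traced by its complex version has Hausdorff dimension $4/3$.
\end{abstract}

\section{Introduction}

Finding the Hausdorff dimension of the graphs of the classical non-differentiable functions is one of the oldest problems in fractal geometry. The central example is the Weierstrass function
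\begin{equation}\label{weier}
W(x)=\sum_{n\geq 0}\lambda^n\cos(2\pi b^nx+\theta_n),\qquad b>1,\quad 1/b<\lambda<1,\quad \theta_n\in\R .
\end{equation}
We write $\hd$ for Hausdorff dimension. A conjecture going back to Mandelbrot \cite{mandelbrot}, see also Berry and Lewis \cite{berrylewis}, predicts that
\begin{equation}\label{conj}
\hd \gr W=2+\frac{\log\lambda}{\log b}.
\end{equation}
The box dimension has this value \cite{kmy}. Mauldin and Williams \cite{mw} proved \eqref{conj} up to an error $O(1/\log b)$ when the right hand side is fixed and $b$ is large, and Hunt \cite{hunt} proved it almost surely for independent uniformly distributed phases. For integer $b$ and $\theta_n=0$ the graph is invariant under an expanding map. Building on work of Ledrappier \cite{ledrappier}, this case was solved for $\lambda$ close to $1$ by Bara\'nski, B\'ar\'any and Romanowska \cite{bbr} and for all $\lambda$ by Shen \cite{shen}. Ren and Shen \cite{renshen,renshen2} then replaced the cosine by an analytic periodic function, possibly vector valued, still with integer $b$. For general $b$ or general phases the graph has no such invariance, so these results do not apply, and nor does the recent theory of surface repellers \cite{lptx}. As far as we know, \eqref{conj} has remained open in these cases. We prove it for all parameters, see Corollary \ref{weiercor}. The same method gives the Hausdorff dimension of the graph and the image of Riemann's function, see Theorem \ref{riemann}.

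Our starting point is the strategy of Fraser's nonlinear projection theorem for Assouad dimension \cite{fraser}. To bound a nonlinear image from below, he passes to a tangent, where the map linearises, and applies a projection theorem with a very small exceptional set, due to Orponen \cite{orponen}. The problem \eqref{conj} also concerns nonlinear projections. On a short interval, $W$ is the sum of a high frequency part and a smooth low frequency part $g$. Its values are therefore obtained from the graph of the high frequency part by the map $(u,y)\mapsto y+g(u)$, and we must show that they are spread out. After passing to tangents we are free to change the very low frequencies, and to first order this tilts a linear projection. Wu \cite{wu} discovered that, for statistically self-similar measures, a small tilt of an exceptional projection raises the dimension by a definite amount; a related mechanism appears in \cite{orponen2}. Our tilts preserve the distribution of the tangents, so they cannot raise the dimension. Hence the projection was not exceptional.

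For some algebraic $b$, and for Riemann's function, the available perturbations are not tilts to first order. We therefore prove a version of Wu's principle for perturbations of arbitrary order. Like his, it rests on Hochman's inverse theorem for entropy \cite{hochman1,hochman2}. We also use the ideas of dimension conservation \cite{furstenberg} and local entropy averages \cite{hs}, in forms which we prove directly.

\section{A dimension theorem via tangents}

Fix $\alpha\in(0,1)$. The \emph{blow-ups} of a continuous function $f:\R\to\C$ are
\[
f^{x,n}(u)=2^{\alpha n}\big(f(x+2^{-n}u)-f(x)\big),\qquad x\in\R,\ n\in\Z .
\]
They belong to the Polish space $\mathcal{C}$ of continuous functions $F:\R\to\C$ with $F(0)=0$, with the topology of locally uniform convergence. A \emph{tangent distribution} of $f$ at $x$ is a weak limit point, as $N\to\infty$, of
\[
P_{x,N}=\frac1N\sum_{n=0}^{N-1}\delta_{f^{x,n}} .
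\]
We call a probability measure $P$ on $\mathcal C$ \emph{self-affine} if it is invariant under all the maps $F\mapsto F^{x,n}$. Ergodicity always refers to the map $SF=F^{0,1}$. We write $\|F\|$ for the supremum norm on $[0,1]$ and $\osc_I F$ for the diameter of $F(I)$. A \emph{field} is a Borel map $F\mapsto G_F\in C([0,1],\R^N)$, for some $N$, defined $P$ almost everywhere.

Throughout, $\Pi:\C\to\R^d$ is a real linear surjection, so that $d\in\{1,2\}$, and
\[
e_d=\min\{d,\,1/\alpha\}.
\]
The next definition asks for perturbations which preserve $P$ and whose successive Taylor coefficients separate points.

\begin{defn}\label{flex}
An ergodic self-affine measure $P$ with $\int\|F\|\,dP<\infty$ is \emph{flexible} if for every $\Pi$ there is a finite or infinite sequence of fields $J^0=\Pi F,J^1,J^2,\dots$, each obtained from the previous one by appending finitely many fields as new coordinates, with the following properties.
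\begin{enumerate}
\item (Scaling) For each $J=J^j$ there is $C$ such that, for almost all $F$, all $a\in\{0,1\}$, all $u\in[0,1]$ and all intervals $I\subseteq[0,1]$,
\[
J_F\big(\tfrac{a+u}{2}\big)=J_F\big(\tfrac a2\big)+MJ_{F^{a/2,1}}(u),\qquad \osc_I J_F\leq C(\osc_IF+|I|^\alpha),
\]
where $M=M(F,a)$ is an invertible matrix with $\|M^{-1}\|\leq C$.
\item (Separation) For almost all $F$, the functions $J^j_F$ together separate the points of $[0,1]$.
\item (Perturbation) If $G$ is one of the fields appended to $J^{j-1}$, then there are $P$-preserving maps $\Phi_i$, diffeomorphisms $\varphi_i$ of $[0,1]$ with $\varphi_i'\to1$ uniformly, matrices $L_i\to0$, positive numbers $\eps_i\to0$ and random matrices $\xi_i=\xi_i(F)$ such that
\begin{equation}\label{perturb}
\Pi(\Phi_iF)\circ\varphi_i=\Pi F+L_iJ^{j-1}_F+\eps_i\big(\xi_iG_F+o(1)\big),
\end{equation}
where $\|o(1)\|\to0$ in probability. The norms $\|\xi_i\|$ are tight, and for every $\kappa>0$ there is $\eta>0$ such that
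\begin{equation}\label{nondeg}
\liminf_{i\to\infty}P\big(B\cap\{|\xi_iv|\geq\eta|v|\text{ for all }v\}\big)>\eta\qquad\text{whenever }P(B)\geq\kappa .
\end{equation}
\end{enumerate}
\end{defn}

The conditions on $\xi_i$ hold trivially when $\xi_i$ is the identity, as it will be in all but one instance below.

\begin{thm}\label{main}
Let $f:\R\to\C$ be continuous. Suppose that, for Lebesgue almost all $x$, the sequence $(P_{x,N})_N$ is tight and almost every ergodic component of each tangent distribution at $x$ is flexible. Then, for every $\Pi$ and every Borel set $E\subseteq\R$ of positive Lebesgue measure,
\[
\hd \Pi f(E)\geq e_d\qquad\text{and}\qquad\hd\gr(\Pi f|_E)\geq1+(1-\alpha)e_d .
\]
\end{thm}

For $d=1$ the second bound is $2-\alpha$. The blow-ups of a locally Lipschitz function tend to zero, so the hypotheses are unaffected if such a function is added to $f$. We prove Theorem \ref{main} in Section \ref{mainproof}.

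\section{Applications}

\subsection{Weierstrass functions}

Tangents only detect the limiting ratio of consecutive frequencies. We can therefore treat a wider class of series than \eqref{weier}.

\begin{thm}\label{lacunary}
Let $\alpha\in(0,1)$, let $b_n>0$ satisfy $b_{n+1}/b_n\to b\in(1,\infty)$, and let $c_n\in\C$ satisfy $0<\inf|c_n|\leq\sup|c_n|<\infty$. Put
\[
f(x)=\sum_{n\geq0}c_nb_n^{-\alpha}e^{ib_nx}.
\]
For every Borel set $E\subseteq \R$ of positive Lebesgue measure,
\[
\hd\gr(\re f|_E)=2-\alpha,
\]
and moreover $\hd f(E)=\min\{2,1/\alpha\}$ and $\hd\gr(f|_E)=\min\{3-2\alpha,1/\alpha\}$.
\end{thm}

The proof is given in Section \ref{weierproof}.

\begin{cor}\label{weiercor}
The formula \eqref{conj} holds for all real $b>1$, all $\lambda\in(1/b,1)$ and all sequences $(\theta_n)$.
\end{cor}

\begin{proof}
Take $\alpha=-\log\lambda/\log b$, $b_n=2\pi b^n$ and $c_n=(2\pi)^\alpha e^{i\theta_n}$.
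\end{proof}

The conclusions of Theorem \ref{lacunary} also hold for the Weierstrass--Mandelbrot function $\sum_{n\in\Z}b^{-\alpha n}e^{i\theta_n}(1-e^{ib^nx})$ of \cite{berrylewis}, since the terms with $n<0$ sum to a Lipschitz function.

\subsection{Riemann's function}

Riemann's function is the imaginary part of
\[
R(x)=\sum_{n\geq1}\frac{e^{\pi in^2x}}{n^2}.
\]
Duistermaat \cite{duistermaat} described its self-similarity near rational points. Chamizo and C\'ordoba \cite{cc} showed that its graph has box dimension $5/4$, leaving the Hausdorff dimension undetermined. The planar curve $x\mapsto R(x)+\pi ix/2$ arises, up to similarity, in the motion of polygonal vortex filaments \cite{dlhv}. Eceizabarrena \cite{ece} proved that its Hausdorff dimension lies between $1$ and $4/3$. We find both dimensions.

\begin{thm}\label{riemann}
Let $h:\R\to\C$ be Lipschitz and let $E\subseteq\R$ be a Borel set of positive Lebesgue measure. Then
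\[
\hd(R+h)(E)=\frac43,
\]
and the graphs over $E$ of the real and imaginary parts of $R+h$ have Hausdorff dimension $5/4$.
\end{thm}

The proof is given in Section \ref{riemannproof}.

\section{Proof of the dimension theorem}\label{mainproof}

\subsection{Tangents}

We first check that tangent distributions are self-affine. Analogous statements are known for measures \cite{mp} and for random fields \cite{falconer}. Write $\tau_vF=F^{v,0}$ and note that $S^k\tau_v=\tau_{2^kv}S^k$.

\begin{lma}\label{invariance}
Let $f$ be continuous. For almost all $x$, every tangent distribution of $f$ at $x$ is self-affine, and so are almost all of its ergodic components.
\end{lma}

\begin{proof}
Invariance under the homeomorphism $S$ is immediate. Let $g$ be bounded and continuous on $\mathcal C$, let $\chi$ be a smooth bump function, and put $\tilde g=\int\chi(w)\,g\circ\tau_w\,dw$. The function $g_n(x)=\tilde g(f^{x,n})$ is bounded, with derivative $O(2^n)$. For fixed $v$ the same is true of $D_n=g_n(\cdot+2^{-n}v)-g_n$, which also has a primitive of size $O(2^{-n})$. Integration by parts gives $\int_ID_nD_k=O(2^{-|n-k|})$ on any bounded interval $I$. So $N^{-1}\sum_{n<N}D_n$ has squared $L^2(I)$ norm $O(1/N)$. It therefore tends to zero almost everywhere along the squares, and then along all $N$ by boundedness. Using countably many $g,\chi,v$, we conclude that for almost all $x$ every tangent distribution $P$ is invariant under all $\tau_v$.

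If $g\in L^2(P)$ is $S$-invariant, then
\[
\|g\circ\tau_v-g\|_2=\|g\circ\tau_v\circ S^k-g\circ S^k\|_2=\|g\circ\tau_{2^{-k}v}-g\|_2\to0 .
\]
Thus $g$ is $\tau_v$-invariant. It follows that almost every ergodic component is $\tau_v$-invariant for all rational $v$, and hence for all $v$.
\end{proof}

\subsection{Flexible tangents have no exceptional projections}

The main step towards Theorem \ref{main} is the following estimate for the time which a tangent spends near zero.

\begin{prop}\label{key}
Let $P$ be flexible. For all $\Pi$ and all $\eps>0$,
\[
P\Big(\Leb\{u\in[-1,1]:|\Pi F(u)|\leq r\}\geq r^{e_d-\eps}\Big)\to0\qquad\text{as }r\to0 .
\]
\end{prop}

We need some preparation concerning entropy. Logarithms are to base $2$. We write $\mathcal D_n$ for the partition into dyadic cubes of side $2^{-n}$, and $[Y]_n$ for the cube containing $Y$. For a compactly supported probability measure $\nu$ on $\R^N$ let
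\[
H_l(\nu)=\frac1lH(\nu,\mathcal D_l\,|\,\mathcal D_0)\in[0,N].
\]
We use two standard facts.
\begin{itemize}
\item[(E1)] $H_l$ is concave, and changes by $O(1/l)$ under a bi-Lipschitz map, with a constant depending on the bi-Lipschitz constants. In particular $H_l(\nu*\beta)\geq H_l(\nu)-O(1/l)$.
\item[(E2)] If $|Y-Y'|\leq2^{-l}$ outside an event of probability $p$, then the values of $H_l$ on the laws of $Y$ and $Y'$ differ by at most $Np+O(1/l)$. (Condition on whether the event occurs.)
\end{itemize}

Fix a flexible $P$ and a map $\Pi$. Let $F$ have law $P$, let $U$ be independent and uniform on $[0,1]$, and put $X=\Pi F(U)$. Let $\nu_F$ be the law of $X$ given $F$. We write $H_F$ for entropy computed with $F$ fixed, and $H=\E H_F$. Mutual information $I$ is likewise conditional on $F$. Put $\Lambda(F)=\log(2+\|F\|)$, so that $\Lambda\in L^2(P)$.

Let $A_m=[U]_m$, with left endpoint $x_m$, and put $F^{(m)}=F^{x_m,m}$ and $U_m=2^m(U-x_m)$. Then $F^{(m)}$ has law $P$, the point $U_m$ is uniform and independent of $(F,A_m)$, and
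\begin{equation}\label{local}
X=\Pi F(x_m)+2^{-\alpha m}\,\Pi F^{(m)}(U_m).
\end{equation}
We have $\E(g(F^{(m)})\,|\,F)=\T^mg(F)$, where $\T g(F)=\frac12g(F^{0,1})+\frac12g(F^{1/2,1})$. If $\T g=g$ in $L^2(P)$, then $g\circ S=g$ by strict convexity of the norm, so $g$ is constant. By the mean ergodic theorem, the Ces\`aro averages of $\T^mg$ converge in $L^2$ to $\E g$ for every $g\in L^2(P)$.

The first lemma is a form of Furstenberg's dimension conservation \cite{furstenberg}.

\begin{lma}\label{chain}
Let $J=J^j$, let $K>0$ be such that $\|M^{-1}\|\leq2^K$ in the scaling property, and put $c_j=H(A_1\,|\,J_F(U))$. Then
\[
H(A_m\,|\,J_F(U))=c_jm\qquad\text{and}\qquad H\big(A_m\,\big|\,[J_F(U)]_{\lceil Km\rceil}\big)=c_jm+o(m).
\]
\end{lma}

\begin{proof}
Given $F$ and $A_k$, the vectors $J_F(U)$ and $J_{F^{(k)}}(U_k)$ determine each other. Hence $H(A_{k+1}\,|\,A_k,J_F(U))=c_j$. The chain rule gives the first formula, and with it the lower bound in the second.

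Let $\eps>0$. By truncating and approximating the conditional probabilities, we find probability vectors $p(\,\cdot\,|F,y)$ on the two halves of $[0,1]$, bounded below and uniformly continuous in $(F,y)$, such that $-\E\log p(A_1|F,J_F(U))<c_j+\eps$. Given $F$ and $A_k$, the cube $[J_F(U)]_{\lceil Km\rceil}$ determines a point $y_k$ within $O(2^{-K(m-k)})$ of $J_{F^{(k)}}(U_k)$. Gibbs' inequality for the vector $p(\,\cdot\,|F^{(k)},y_k)$ gives
\[
H\big(A_{k+1}\,\big|\,A_k,[J_F(U)]_{\lceil Km\rceil}\big)\leq c_j+2\eps
\]
once $m-k$ is large in terms of $\eps$. Now sum over $k<m$.
\end{proof}

Put $e=e(\Pi)=(1-c_0)/\alpha$. It is important that the bound in part (i) of the next lemma holds at every scale $n$.

\begin{lma}\label{dimension}
We have $e\leq e_d$, and the following hold.
\begin{enumerate}
\item[(i)] $H([X]_{n+l}\,|\,[X]_n)\leq el+O(1)$, uniformly in $n,l\geq0$.
\item[(ii)] $H_l(\nu_F)\to e$ in $L^1(P)$.
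\item[(iii)] Suppose that $d=2$ and that $e(\rho\Pi)=1$ for every orthogonal projection $\rho$ onto a line. Then $\E\sup_\rho\,(1-H_l(\rho\nu_F))^+\to0$, the supremum being over such projections.
\end{enumerate}
\end{lma}

\begin{proof}
By \eqref{local}, $H([X]_{\lceil\alpha m\rceil}\,|\,A_m)=O(\E\Lambda)=O(1)$. Lemma \ref{chain} with $K=\alpha$ then gives $H([X]_{\lceil\alpha m\rceil})=(1-c_0)m+o(m)$. Therefore $\E H_l(\nu_F)\to e$, and $e\leq e_d$. For (i), take $m=\lceil l/\alpha\rceil$ and use \eqref{local} to get
\[
H([X]_{n+l})\leq I(A_m;X)+H([X]_{n+l}\,|\,A_m)=(1-c_0)m+H([X]_n)+O(1).
\]

Next let $\rho$ be any orthogonal projection in $\R^d$, let $p\geq1$, and suppose $|k-\alpha m|\leq1$. By \eqref{local},
\begin{equation}\label{component}
\begin{split}
H_F([\rho X]_{k+p}\,|\,[X]_k)&\geq H_F([\rho X]_{k+p}\,|\,A_m)-H_F([X]_k\,|\,A_m)\\
&\geq \T^m\big(pH_p(\rho\nu)-C\Lambda\big)(F),
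\end{split}
\end{equation}
where $H_p(\rho\nu)$ denotes the function $F\mapsto H_p(\rho\nu_F)$. Take $\rho$ to be the identity and $k=\lfloor\alpha m\rfloor$, and sum over $0\leq m<l/\alpha$. Each increment $H_F([X]_{n+1}\,|\,[X]_n)$ is counted at most $p/\alpha+1$ times, so
\begin{equation}\label{average}
H_l(\nu_F)\geq\frac p{p+\alpha}\cdot\frac\alpha l\sum_{m<l/\alpha}\T^m\Big(H_p(\nu)-\frac{C\Lambda}p\Big)(F)-\frac{dp}l .
\end{equation}
Letting $l\to\infty$ and then $p\to\infty$ shows that $\E(e-H_l(\nu_F))^+\to0$. Since the means converge to $e$, this proves (ii).

For (iii), note that $\|\rho'-\rho\|\leq2^{-p}$ implies $H_p(\rho'\nu)\geq H_p(\rho\nu)-C\Lambda/p$. So \eqref{average}, applied to $\rho'\Pi$, bounds $H_l(\rho'\nu_F)$ from below by the same ergodic average for all such $\rho'$. Given $\eps>0$, the limit of this average exceeds $1-\eps$ if $p=p(\rho)$ is large. Finitely many of these neighbourhoods cover all lines, and (iii) follows.
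\end{proof}

A \emph{level $k$ component} of a measure is its normalised restriction to a cube of $\mathcal D_k$, rescaled to the unit cube. A random component is chosen according to the mass of the cube. We use the following inverse theorem of Hochman \cite[Theorem 2.8]{hochman2}, which for $d=1$ goes back to \cite{hochman1}. The term $C/p$ absorbs the difference between our normalisation and his.

\begin{thm}\label{inverse}
For all $\eps,Q>0$ and $p\geq1$ there is $\delta>0$ such that the following holds for all large $l$. If $\nu,\beta$ are probability measures on $[-Q,Q]^d$ with $H_l(\nu*\beta)<H_l(\nu)+\delta$, then there are subspaces $V_0,\dots,V_l$ of $\R^d$ with this property. If $k$ is uniform in $\{0,\dots,l\}$ and $\nu',\beta'$ are random level $k$ components of $\nu,\beta$, then with probability greater than $1-\eps$
\[
H_p(\nu')\geq H_p(\rho_k\nu')+\dim V_k-\eps-C/p,
\]
and $\beta'$ gives mass at least $1-\eps$ to the $\eps$-neighbourhood of a translate of $V_k$. Here $\rho_k$ is the orthogonal projection onto $V_k^\perp$, and $C$ depends only on $d$.
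\end{thm}

\begin{lma}\label{growth}
Suppose $e<d$, and if $d=2$ assume the hypothesis of Lemma \ref{dimension}(iii). For all $\kappa,Q>0$ there are $\delta>0$ and sets $\Omega_l$ with $P(\Omega_l)\to1$ such that
\[
H_l(\nu_F*\beta)\geq H_l(\nu_F)+\delta
\]
whenever $l$ is large, $F\in\Omega_l$, both measures are supported in $[-Q,Q]^d$, and $H_l(\beta)\geq\kappa$.
\end{lma}

\begin{proof}
Let
\[
\Delta_p=(e-H_p(\nu))^++\Lambda/p+\sup_\rho\,(1-H_p(\rho\nu))^+,
\]
omitting the last term if $d=1$. Fix a small $\eps>0$, use Lemma \ref{dimension} to choose $p$ with $\E\Delta_p<\eps$, and take $\delta$ from Theorem \ref{inverse}. Put $t_k=\T^{\lceil k/\alpha\rceil}\Delta_p(F)$. Let $\Omega_l$ be the set where $H_l(\nu_F)\leq e+\eps$ and the average of $t_0,\dots,t_l$ is at most $2\eps/\alpha$. Then $P(\Omega_l)\to1$.

Suppose the conclusion fails for some $F\in\Omega_l$ and $\beta$, and let $V_k$ be the subspaces from Theorem \ref{inverse}. Let $q_k$ be the probability that its conclusion fails at level $k$, so that the $q_k$ have average less than $\eps$. Let $\sigma$ be the proportion of $k$ with $V_k\neq\{0\}$. The mean of $H_p(\nu')$ at level $k$ is $a_k=H_F([X]_{k+p}\,|\,[X]_k)/p$. By \eqref{component}, $a_k\geq e-Ct_k$ for all $k$. If $V_k\neq\{0\}$, then \eqref{component} shows that the mean of $H_p(\rho_k\nu')$ is at least $d-\dim V_k-Ct_k$, and so $a_k\geq d-\eps-Ct_k-Cq_k$. The average of the $a_k$ is $H_l(\nu_F)+O(p/l)$. Hence $\sigma(d-e)\leq C\eps$ for large $l$.

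Now put $p'=\lfloor\log(1/\eps)\rfloor$. A component $\beta'$ with mass at least $1-\eps$ in a ball of radius $\eps$ has $H_{p'}(\beta')\leq C\eps+C/p'$. Averaging over levels and components gives
\[
H_l(\beta)\leq d\sigma+C\eps+C/p'+O(p'/l).
\]
This is less than $\kappa$ if $\eps$ was chosen small enough and $l$ is large, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We first show that $e=e_d$. We treat all maps $\Pi$ with $d=1$ before those with $d=2$, so that in the latter case the hypothesis of Lemma \ref{dimension}(iii) is available. Suppose that $e<e_d$. Then Lemma \ref{growth} applies, and $c_0>0$.

\medskip\noindent\emph{Step 1: a field which varies along fibres.}
By separation and martingale convergence, $\inf_jc_j=0$. Choose $j$ with $c_j<c_{j-1}$ and put $V=J^{j-1}_F(U)$. With $K$ chosen for $J^j$ and $l=\lceil Km\rceil$, Lemma \ref{chain} gives
\[
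H([J^j_F(U)]_l\,|\,V)\geq H(A_m\,|\,V)-H(A_m\,|\,[J^j_F(U)]_l)=(c_{j-1}-c_j)m-o(m).
\]
So one of the fields $G$ appended to $J^{j-1}$ satisfies $\limsup_lH([G_F(U)]_l\,|\,V)/l>0$. Let $\gamma_U$ be the conditional law of $G_F(U)$ given $(F,V)$, regarded as a function of $(F,U)$. Then $\limsup_l\E H_l(\gamma_U)>0$. As $H_l$ is bounded, there are $\kappa>0$ and an infinite set $\mathcal L$ such that the events
\[
B_l=\big\{F:\ \Leb\{u\in[0,1]:H_l(\gamma_u)\geq2\kappa\}\geq\kappa\big\}
\]
satisfy $P(B_l)\geq\kappa$ for $l\in\mathcal L$.

\medskip\noindent\emph{Step 2: the perturbed projection is locally a convolution.}
Take the perturbations \eqref{perturb} for $G$. By moving a bounded factor into $\xi_i$, we may assume that $\eps_i=2^{-\alpha m}$ for an integer $m=m(i)\to\infty$. In this step $l$ is fixed and $i\to\infty$; implied constants do not depend on $l$. Write $\mathsf H(Z\,|\,\cdot\,)$ for the expectation of $H_l$ of the conditional law of $Z$. Let
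\[
Z=\eps_i^{-1}\,\Pi(\Phi_iF)(\varphi_i(U)),\qquad Y=\eps_i^{-1}\big(\Pi F(U)+L_iV\big).
\]
The function $\Phi_iF$ has law $P$, and $\varphi_i(U)$ has density at most $1+o(1)$. So Lemma \ref{dimension}(i) and (E1) give
\begin{equation}\label{upper}
\mathsf H(Z\,|\,F)\leq e+O(1/l)+o(1).
\end{equation}

Given $(F,U)$, choose $\tilde U$ uniformly in $A_m$. Both $U$ and $\tilde U$ are uniform given $F$, and $|U-\tilde U|\leq2^{-m}$. By Lusin's theorem, the Wasserstein distance between $\gamma_U$ and $\gamma_{\tilde U}$ tends to zero in probability. We can therefore choose $G'$ and $G''$, with laws $\gamma_U$ and $\gamma_{\tilde U}$ given $(F,U,\tilde U)$, such that $G'-G''\to0$ in probability.

By \eqref{perturb}, $Z-Y-\xi_iG_F(U)\to0$ in probability. Given $F$, the pairs $(V,G_F(U))$ and $(V,G')$ have the same law, and $Y$ is a function of $V$. Using (E2), the tightness of $\|\xi_i\|$, and concavity,
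\[
\mathsf H(Z\,|\,F)=\mathsf H(Y+\xi_iG''\,|\,F)+O(1/l)+o(1)\geq\mathsf H(Y+\xi_iG''\,|\,F,\tilde U)-O(1/l)-o(1).
\]
Given $(F,\tilde U)$, the point $U$ is uniform in $A_m$ and independent of $G''$. By \eqref{local} and the oscillation bound in Definition \ref{flex}, $Y$ differs from $\Pi F^{(m)}(U_m)$ by a vector depending only on $(F,A_m)$, plus an error of size at most $C\|L_i\|(1+\|F^{(m)}\|)$. This error tends to zero in probability. Another use of (E2), together with \eqref{upper}, gives
\begin{equation}\label{conv}
\E H_l\big(\nu_{F^{(m)}}*\xi_i\gamma_{\tilde U}\big)\leq e+O(1/l)+o(1).
\end{equation}

\medskip\noindent\emph{Step 3: the convolution gains entropy.}
Take $\eta$ from \eqref{nondeg}. For $l\in\mathcal L$ and large $i$, with probability at least $\kappa\eta$ we have both $H_l(\gamma_{\tilde U})\geq2\kappa$ and $|\xi_iv|\geq\eta|v|$ for all $v$. Choose $Q$, independent of $i$ and $l$, such that $\|\xi_i\|$, $\|\xi_iG_F\|$ and $\|\Pi F^{(m)}\|$ are all at most $Q$ outside an event of probability $\kappa\eta/4$. Take $\delta$ and $\Omega_l$ from Lemma \ref{growth}. For large $l$, the probability that $F^{(m)}\notin\Omega_l$ is less than $\kappa\eta/4$.

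On the remaining event, which has probability at least $\kappa\eta/2$, we have $H_l(\xi_i\gamma_{\tilde U})\geq\kappa$ by (E1), and Lemma \ref{growth} applies. Off this event we use (E1). Therefore the left side of \eqref{conv} is at least
\[
\E H_l(\nu_F)+\delta\kappa\eta/2-O(1/l).
\]
Letting $i\to\infty$ and then $l\to\infty$ in $\mathcal L$ gives $e+\delta\kappa\eta/2\leq e$. This contradiction proves that $e=e_d$.

\medskip\noindent\emph{Step 4: from entropy to measure.}
Let $I_l=-l^{-1}\log\nu_F([X]_l)$, so that $\E I_l\to e_d$. Given $F$, the point $X$ lies in one of at most $2^{dl+C\Lambda}$ cubes of $\mathcal D_l$. Hence $I_l>d+C\Lambda/l+t$ with probability at most $2^{-tl}$, and in particular the $I_l$ are uniformly integrable. Similarly, if $m=\lceil l/\alpha\rceil$, then on the event $\|F^{(m)}\|\leq Q$ the point $X$ lies in one of $O_Q(2^m)$ cubes determined by $F$. Hence $(I_l-1/\alpha)^+\to0$ in probability. It follows that $(I_l-e_d)^+\to0$ in $L^1$, and so $I_l\to e_d$ in $L^1$.

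The ratio $\nu_F(B(X,2^{-l}))/\nu_F([X]_l)$ has expectation at most $3^d$. Thus $\nu_F(B(X,r))\leq r^{e_d-\eps/2}$ with probability tending to $1$. Finally, condition on $U\in[1/4,3/4]$. Then $F^{U,2}$ has law $P$, and
\[
\Leb\{u\in[-1,1]:|\Pi F^{U,2}(u)|\leq r\}\leq4\nu_F(B(X,r)).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We return from the tangents to $f$ by a counting version of local entropy averages \cite{hs}. Write $e=e_d$, fix $0<\eps<\alpha e/3$, and put $r_l=2^{-(\alpha-\eps)l}$. Let $\mathcal O_l$ be the open set of $F\in\mathcal C$ such that
\begin{equation}\label{good}
\sup_{|u|\leq2^{-l}}|\Pi F(u)|<r_l\qquad\text{and}\qquad\Leb\{u\in[-1,1]:|\Pi F(u)|\leq3r_l\}<2^{-(\alpha e-3\eps)l}.
\end{equation}
By $S$-invariance and Proposition \ref{key}, $P(\mathcal O_l)\to1$ for flexible $P$, and so also for mixtures of flexible measures. For almost all $x$ the tangent distributions at $x$ form a compact set, which is covered by the open sets $\{P:P(\mathcal O_l)>1-\eps\}$ with $l\geq1/\eps$. Hence there are $L$ and a Borel set $E'\subseteq E$ of positive measure, contained in an interval of $\mathcal D_0$, with the following property. For all $x\in E'$ and $N\geq L$ there is $l\in[1/\eps,L]$ such that $f^{x,n}\notin\mathcal O_l$ for fewer than $\eps N$ of the integers $0\leq n<N$. Call these $n$ bad.

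Fix $N\geq L$, an integer $0\leq k\leq N$, an interval $I\in\mathcal D_k$ and $y\in\R^d$. To each $x\in E'$ assign a \emph{pattern}, consisting of such an $l$, a residue class modulo $l$ containing fewer than $\eps N/l$ bad integers, and the set of bad integers in that class. There are at most $2L^22^{\eps N}$ patterns. Let $A$ be the set of $x\in E'\cap I$ which have a given pattern and satisfy $|\Pi f(x)-y|\leq2^{-\alpha N}$. Let $A(n)$ be the union of the intervals of $\mathcal D_n$ which meet $A$.

Suppose that $n\in[k,N-l]$ lies in the residue class and is not bad. Let $x,x'\in A$ lie in the same interval of $\mathcal D_n$. By the first condition in \eqref{good} at $x'$, every $w\in[x']_{n+l}$ satisfies
\[
|\Pi f(w)-\Pi f(x)|\leq2^{-\alpha n}r_l+2\cdot2^{-\alpha N}\leq3\cdot2^{-\alpha n}r_l .
\]
The second condition at $x$ then shows that $\Leb A(n+l)\leq2^{-(\alpha e-3\eps)l}\Leb A(n)$. There are at least $(N-k-\eps N)/l-2$ such $n$. Summing over patterns,
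\[
\Leb\{x\in E'\cap I:|\Pi f(x)-y|\leq2^{-\alpha N}\}\leq C_L\,2^{-k-\alpha e(N-k)+5\eps N}.
\]
Put $r=2^{-\alpha N}$. With $k=0$, the image of $\Leb|_{E'}$ under $\Pi f$ gives mass $O(r^{e-5\eps/\alpha})$ to every ball of radius $r$. With $k=\lfloor\alpha N\rfloor$, its lift to the graph gives mass $O(r^{1+(1-\alpha)e-5\eps/\alpha})$ to every such ball. The mass distribution principle completes the proof, since $\eps$ was arbitrary. \qed

\section{Proof of Theorem \ref{lacunary}}\label{weierproof}

The function $f$ is $\alpha$-H\"older. This gives the three upper bounds, and shows that the blow-ups lie in a compact subset of $\mathcal C$. By Theorem \ref{main} it remains to verify flexibility.

\subsection{The tangents and their symmetries}

We have
\[
f^{x,n}(u)=\sum_kc_ke^{ib_kx}(2^{-n}b_k)^{-\alpha}\big(e^{i2^{-n}b_ku}-1\big).
\]
By reindexing and dominated convergence, every limit point as $n\to\infty$ has the form
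\begin{equation}\label{model}
F=\sum_{k\in\Z}z_kE_k,\qquad E_k(u)=(sb^k)^{-\alpha}\big(e^{isb^ku}-1\big),
\end{equation}
where $s\in[1,b)$ and $\inf|c_n|\leq|z_k|\leq\sup|c_n|$. Note that $\|E_k\|\leq C\min\{b^{(1-\alpha)k},b^{-\alpha k}\}$. The parameters $(s,z)$ are determined by $F$, through the Fourier coefficients of the almost periodic functions $F(\cdot+v)-F$. By Lemma \ref{invariance}, it suffices to show that every ergodic self-affine $P$ carried by the functions \eqref{model} is flexible.

The map $\tau_v$ fixes $s$ and multiplies $z_k$ by $e^{isb^kv}$. Let $\mathbb G$ be the closure of $\{(b^kv)_k:v\in\R\}$ in $(\R/2\pi\Z)^\Z$. Conditioning on $s$, we see that $P$ is preserved by
\[
\Phi_\psi:(s,(z_k))\mapsto(s,(z_ke^{i\psi_k}))
\]
for every $\psi\in\mathbb G$. By Kronecker's theorem, $\mathbb G$ consists of the sequences $(\chi(b^k))_k$, where $\chi:\Z[b,b^{-1}]\to\R/2\pi\Z$ is an additive homomorphism.

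\subsection{The fields}

We take all $\varphi_i$ to be the identity. Our last field will be $G(u)=u$. It has the scaling property, and ensures separation. To obtain it in \eqref{perturb} we construct a sequence of $\psi\in\mathbb G$ such that
\begin{equation}\label{last}
\Pi\Phi_\psi F=\Pi F+LJ_F+\Pi\sum_{k\leq0}w_kb^{-(1-\alpha)k}z_kE_k+o(\eps),
\end{equation}
where $J$ consists of the earlier fields, $L\to0$, and the deterministic summable sequences $w$ satisfy
\begin{equation}\label{weak}
0<\eps=\|w\|_{\ell^2}\to0,\qquad w_k/\eps\to0\quad\text{for each fixed }k .
\end{equation}
There are two cases.

\medskip\noindent Case 1: Suppose $1\notin b\Z[b]$. Choose $\chi$ which vanishes on $b\Z[b]$ and has $\chi(1)\neq0$. Put $\psi_k=\chi(b^{k+n})$, where $n\to\infty$. Then $\psi_k=0$ for $k>-n$, and $\psi_{-n}\neq0$. So \eqref{last} and \eqref{weak} hold with $J=J^0$, $L=0$ and $w_k=(e^{i\psi_k}-1)b^{(1-\alpha)k}$.

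\medskip\noindent Case 2: Suppose $1\in b\Z[b]$. Then $1/b$ is an algebraic integer. The product of its conjugates is a non-zero integer, so $b$ has a conjugate $\beta$ with $0<|\beta|<1$. For every $t\in\C$ the sequence $\psi_k=\re(t\beta^k)$ defines an element of $\mathbb G$. Define $\gamma>0$ by $b^{1-\alpha}=|\beta|^{-\gamma}$, and let $q$ be the integer with $q<\gamma\leq q+1$. For $0\leq j\leq q$ put
\[
Q^{j,t}_F=\frac1{j!}\sum_{k\in\Z}\big(i\re(t\beta^k)\big)^jz_kE_k .
\]
Since $j<\gamma$, the terms with $k\leq0$ sum to a Lipschitz function. The other terms sum to an $\alpha$-H\"older function, and both bounds are uniform in $F$.

Obtain $J^j$ from $J^{j-1}$ by appending $\Pi Q^{j,t}$ for $j+1$ pairwise non-parallel values of $t$. As a function of $t\in\R^2$, $Q^{j,t}$ is a homogeneous polynomial of degree $j$, so these values determine all others linearly. Let $n$ be the integer with $sb^n/2\in[1,b)$; it takes at most two values. Reindexing the series gives
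\[
Q^{j,t}_F\big(\tfrac{a+u}2\big)-Q^{j,t}_F\big(\tfrac a2\big)=2^{-\alpha}\,Q^{j,t\beta^n}_{F^{a/2,1}}(u).
\]
The substitution $t\mapsto t\beta^n$ acts invertibly on homogeneous polynomials, so the scaling property holds.

Let $R_j(y)=e^{iy}-\sum_{p\leq j}(iy)^p/p!$, so that $|R_j(y)|\leq C|y|^{j+\sigma}$ for all real $y$ and all $\sigma\in[0,1]$. Take $\psi_k=\delta\re(t\beta^k)$ with $\delta\searrow0$. Then
\begin{equation}\label{taylor}
\Phi_\psi F=\sum_{p\leq j}\delta^pQ^{p,t}_F+\sum_{k\in\Z}R_j(\psi_k)z_kE_k .
\end{equation}
Choosing $\sigma>0$ with $j+\sigma<\gamma$ shows that the last sum is $o(\delta^j)$. This proves \eqref{perturb} for $1\leq j\leq q$, with $\eps_i=\delta^j$ and $\xi_i$ the identity.

For the last field, use \eqref{taylor} with $j=q$ and $t=1$, and put $w_k=R_q(\psi_k)b^{(1-\alpha)k}$ for $k\leq0$. Then $|w_k|\leq C|\beta|^{(\gamma-q)|k|}$, so $\eps=\|w\|_{\ell^2}\to0$ by dominated convergence. For each fixed $k\leq0$,
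\[
\lim_{\delta\to0}\frac{(q+1)!\,|w_k|}{\delta^{q+1}}=|\cos(k\arg\beta)|^{q+1}|\beta|^{(q+1-\gamma)k}\geq|\cos(k\arg\beta)|^{q+1}.
\]
The right side is not square summable, so $\eps/\delta^{q+1}\to\infty$ by Fatou's lemma. This gives \eqref{weak}. The terms with $k>0$ in the last sum of \eqref{taylor} contribute $O(\delta^{q+1})=o(\eps)$, so \eqref{last} holds with $J=J^q$.

\subsection{Linearisation}

For $k\leq0$ we have $b^{-(1-\alpha)k}E_k(u)=is^{1-\alpha}u+O(b^k)$ on $[0,1]$, and \eqref{weak} implies that $\sum_{k\leq0}|w_k|b^k=o(\eps)$. So in both cases \eqref{last} takes the form \eqref{perturb}, with $G(u)=u$ and
\[
\xi=\Pi\Big(is^{1-\alpha}\sum_{k\leq0}\frac{w_k}\eps z_k\Big).
\]
It remains to check the conditions on $\xi$. We use a classical argument for lacunary series \cite[Chapter V]{zygmund}.

Let $\zeta$ be any coordinate of $\xi$. By invariance we may compute expectations by replacing $z_k$ with $z_ke^{i\omega_k}$, where $\omega$ is independent and Haar distributed on $\mathbb G$. For fixed $(s,z)$ we then have
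\[
\zeta=\sum_{k\leq0}\big(v_ke^{i\omega_k}+\overline{v_k}e^{-i\omega_k}\big),
\]
where $|v_k|$ is uniformly comparable to $|w_k|/\eps$. The characters of $\mathbb G$ are indexed by $\Z[b,b^{-1}]$. A non-zero number has $O_b(1)$ representations as $\pm b^k\pm b^{k'}$, because the larger power must be comparable to its modulus. Hence $\zeta^2$ is bounded in $L^2(\mathbb G)$. Its constant Fourier coefficient is $2\|v\|_{\ell^2}^2\geq c>0$, and each of its other coefficients tends to zero by \eqref{weak}. So $\zeta^2-2\|v\|_{\ell^2}^2\to0$ weakly. Integrating over $(s,z)$ gives
\[
\E\zeta^4\leq C\qquad\text{and}\qquad\liminf\E(1_B\zeta^2)\geq cP(B)
\]
for every event $B$. The first bound gives tightness. By the Cauchy--Schwarz inequality,
\[
\E(1_B\zeta^2)\leq\eta^2+C^{1/2}P(B\cap\{|\zeta|\geq\eta\})^{1/2},
\]
and \eqref{nondeg} follows for $\eta$ small in terms of $\kappa$. Thus $P$ is flexible. \qed

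\section{Proof of Theorem \ref{riemann}}\label{riemannproof}

We include the short proof of the upper bounds. Parseval's identity gives $\|R(\cdot+\delta)-R\|_{L^2[0,2]}\leq C\delta^{3/4}$. By dyadic chaining, the function $x\mapsto\osc_{[x,x+\delta]}R$ has $L^2$ norm at most $C\sum_{k\geq0}2^{k/2}(2^{-k}\delta)^{3/4}\leq C\delta^{3/4}$. So, for a partition of a bounded interval into intervals $I$ of length $\delta$, the numbers $o_I=\osc_I(R+h)$ satisfy $\sum o_I^2\leq C\delta^{1/2}$. H\"older's inequality gives $\sum o_I^{4/3}\leq C$ and $\sum(1+o_I/\delta)\leq C\delta^{-5/4}$. These are the required bounds for the image and the graphs.

For the lower bounds, let $\alpha=3/4$ and let $\theta(z)=\sum_{n\in\Z}e^{\pi in^2z}$ on the upper half plane. A primitive of $\theta$ has boundary values
\[
f(x)=x+\frac2{\pi i}\big(R(x)-R(0)\big).
\]
Since we may add Lipschitz functions and choose $\Pi$ freely, it suffices to show that $f$ satisfies the hypotheses of Theorem \ref{main}.

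\subsection{The tangents}

We describe the tangents by homogeneous dynamics, as Cellarosi and Marklof \cite{cm} did for limits of theta sums. The metaplectic double cover $\mathrm{Mp}$ of $\mathrm{SL}_2(\R)$ acts on holomorphic functions on the right, by $(\vartheta|g)(z)=g'(z)^{1/4}\vartheta(gz)$, with the branch specified by $g$. The function $\theta^8$ is a modular form of weight $4$ for a subgroup of index $3$ in $\mathrm{SL}_2(\Z)$. Therefore $\theta$ is fixed by a subgroup $\Gamma$ of finite index in the preimage of $\mathrm{SL}_2(\Z)$. Each point $\Gamma g$ of $\Omega=\Gamma\backslash\mathrm{Mp}$ determines a function $\vartheta=\theta|g$, and $\Omega$ has an invariant probability measure.

Write $z=x+iy$ and let $\operatorname{dist}$ be hyperbolic distance. The function $\Theta(z)=y^{1/4}|\theta(z)|$ is $\Gamma$-invariant, and $\Theta(z)\leq y^{1/4}+y^{-1/4}\leq2e^{\operatorname{dist}(z,i)/4}$. Since $y^{1/4}|\vartheta(z)|=\Theta(gz)$, we get
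\[
|\vartheta(x+iy)|\leq Ce^{\operatorname{dist}(gi,\Gamma i)/4}y^{-1/2}
\]
for bounded $x$ and $y\leq1$. Thus the primitives of $\vartheta$ extend continuously to $\R$. Let $F_\vartheta\in\mathcal C$ be the boundary function which vanishes at $0$. It depends continuously on the point of $\Omega$, it determines $\vartheta$, and it is not identically zero. Let $P$ be its law. Then $\int\|F\|\,dP<\infty$, since in a cusp $e^{\operatorname{dist}(gi,\Gamma i)}$ is comparable to the height $Y$, and the measure is $dY/Y^2$.

Let $n_x$ and $a$ be the natural lifts of $z\mapsto z+x$ and $z\mapsto z/2$. Then
\[
(F_\vartheta)^{x,k}=F_{\vartheta|n_xa^k}\qquad\text{and}\qquad f=F_\theta .
\]
So $P$ is self-affine. By Moore's theorem \cite{moore}, an element of a connected simple Lie group with finite centre acts ergodically on the quotient by a lattice if it lies in no compact subgroup. Hence $a$ acts ergodically on $\Omega$, and $P$ is ergodic.

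The set of points of $\Omega$ whose forward $a$-orbit equidistributes has full measure. It is invariant under the positive diagonal elements, since these commute with $a$. It is invariant under the lower unipotent elements $v$, since $a^{-k}va^k\to1$. These elements and the $n_x$ give coordinates on an open subset of $\mathrm{Mp}$. By Fubini's theorem, the orbit of $\Gamma n_x$ equidistributes for almost all $x$. For such $x$ we have $P_{x,N}\to P$, and it remains to show that $P$ is flexible.

\subsection{The fields}

Let $J^j=(G^0,\dots,G^j)$, where
\[
G^j_F(u)=\int_0^uw^j\,d(\Pi F)(w)
\]
is defined by integration by parts. Then $\osc_IG^j_F\leq C_j\osc_IF$. For $\iota\in\{0,1\}$ we have
\[
G^j_F\big(\tfrac{\iota+u}2\big)-G^j_F\big(\tfrac\iota2\big)=2^{-\alpha-j}\int_0^u(\iota+w)^j\,d(\Pi F^{\iota/2,1})(w).
\]
So the scaling property holds, with triangular matrices $M$.

Suppose that $G^j_F(u)=G^j_F(u')$ for all $j$, where $u<u'$. By polynomial approximation, $\Pi F$ is constant on $[u,u']$. By the Schwarz reflection principle, $F$ is analytic on $(u,u')$. Hence $F^{x,k}\to0$ as $k\to\infty$ for some rational $x$. Each $F^{x,k}$ has law $P$ and $P(\{0\})=0$, so this event has probability zero. This proves separation.

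Finally, for small $t>0$ consider the M\"obius map
\[
\varphi_t(w)=\frac{(1-t)w}{1-tw}.
\]
It is a diffeomorphism of $[0,1]$, and $\varphi_t'\to1$ uniformly as $t\to0$. Let $g_t$ be the lift of $\varphi_t^{-1}$ near the identity. The map $\Phi_tF_\vartheta=F_{\vartheta|g_t}$ preserves $P$. By the chain rule $(\vartheta|g_t)(\varphi_t(w))\,\varphi_t'(w)=\varphi_t'(w)^{3/4}\vartheta(w)$. Integrating, and passing to the boundary,
\[
\Pi(\Phi_tF)(\varphi_t(u))=(1-t)^{3/4}\int_0^u(1-tw)^{-3/2}\,d(\Pi F)(w)=(1-t)^{3/4}\sum_{p\leq j}\kappa_pt^pG^p_F(u)+O(t^{j+1}\|F\|),
\]
where $\kappa_p>0$ are the Taylor coefficients of $(1-y)^{-3/2}$. This is \eqref{perturb} for $G^j$, with $\eps_i=(1-t)^{3/4}\kappa_jt^j$ and $\xi_i$ the identity. Thus $P$ is flexible.

Theorem \ref{main} now gives the lower bound $e_2=4/3$ for the image, and $2-3/4=5/4$ for the graphs. \qed

\begin{thebibliography}{KMY84}

\bibitem[BBR14]{bbr}
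K. Bara\'nski, B. B\'ar\'any and J. Romanowska.
On the dimension of the graph of the classical Weierstrass function,
\emph{Adv. Math.}, {\bf 265}, (2014), 32--59.

\bibitem[BL80]{berrylewis}
M. V. Berry and Z. V. Lewis.
On the Weierstrass--Mandelbrot fractal function,
\emph{Proc. Roy. Soc. London Ser. A}, {\bf 370}, (1980), 459--484.

\bibitem[CM16]{cm}
F. Cellarosi and J. Marklof.
Quadratic Weyl sums, automorphic functions and invariance principles,
\emph{Proc. Lond. Math. Soc.}, {\bf 113}, (2016), 775--828.

\bibitem[CC99]{cc}
F. Chamizo and A. C\'ordoba.
Differentiability and dimension of some fractal Fourier series,
\emph{Adv. Math.}, {\bf 142}, (1999), 335--354.

\bibitem[E21]{ece}
D. Eceizabarrena.
On the Hausdorff dimension of Riemann's non-differentiable function,
\emph{Trans. Amer. Math. Soc.}, {\bf 374}, (2021), 7679--7713.

\bibitem[Fa02]{falconer}
K. J. Falconer.
Tangent fields and the local structure of random fields,
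\emph{J. Theoret. Probab.}, {\bf 15}, (2002), 731--750.

\bibitem[Fr23]{fraser}
J. M. Fraser.
A nonlinear projection theorem for Assouad dimension and applications,
\emph{J. Lond. Math. Soc.}, {\bf 107}, (2023), 777--797.

\bibitem[Fu08]{furstenberg}
H. Furstenberg.
Ergodic fractal measures and dimension conservation,
\emph{Ergodic Theory Dynam. Systems}, {\bf 28}, (2008), 405--422.

\bibitem[Ho14]{hochman1}
M. Hochman.
On self-similar sets with overlaps and inverse theorems for entropy,
\emph{Ann. of Math.}, {\bf 180}, (2014), 773--822.

\bibitem[Ho15]{hochman2}
M. Hochman.
On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$,
arXiv:1503.09043.

\bibitem[HS12]{hs}
M. Hochman and P. Shmerkin.
Local entropy averages and projections of fractal measures,
\emph{Ann. of Math.}, {\bf 175}, (2012), 1001--1059.

\bibitem[HV14]{dlhv}
F. de la Hoz and L. Vega.
Vortex filament equation for a regular polygon,
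\emph{Nonlinearity}, {\bf 27}, (2014), 3031--3057.

\bibitem[Hu98]{hunt}
B. R. Hunt.
The Hausdorff dimension of graphs of Weierstrass functions,
\emph{Proc. Amer. Math. Soc.}, {\bf 126}, (1998), 791--800.

\bibitem[KMY84]{kmy}
J. L. Kaplan, J. Mallet-Paret and J. A. Yorke.
The Lyapunov dimension of a nowhere differentiable attracting torus,
\emph{Ergodic Theory Dynam. Systems}, {\bf 4}, (1984), 261--281.

\bibitem[L92]{ledrappier}
F. Ledrappier.
On the dimension of some graphs,
\emph{Contemp. Math.}, {\bf 135}, (1992), 285--293.

\bibitem[LPTX]{lptx}
J. Li, W. Pan, Y. Tong and D. Xu.
Dimensions of surface repellers and attractors of non-linear planar IFSs,
arXiv:2608.30744.

\bibitem[Ma77]{mandelbrot}
B. B. Mandelbrot.
\emph{Fractals: Form, Chance, and Dimension}, W. H. Freeman, 1977.

\bibitem[MW86]{mw}
R. D. Mauldin and S. C. Williams.
On the Hausdorff dimension of some graphs,
\emph{Trans. Amer. Math. Soc.}, {\bf 298}, (1986), 793--803.

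\bibitem[Mo66]{moore}
C. C. Moore.
Ergodicity of flows on homogeneous spaces,
\emph{Amer. J. Math.}, {\bf 88}, (1966), 154--178.

\bibitem[MP98]{mp}
P. M\"orters and D. Preiss.
Tangent measure distributions of fractal measures,
\emph{Math. Ann.}, {\bf 312}, (1998), 53--93.

\bibitem[O21]{orponen}
T. Orponen.
On the Assouad dimension of projections,
\emph{Proc. Lond. Math. Soc.}, {\bf 122}, (2021), 317--351.

\bibitem[O24]{orponen2}
T. Orponen.
On the projections of Ahlfors regular sets in the plane,
arXiv:2410.06872.

\bibitem[RS21]{renshen}
H. Ren and W. Shen.
A dichotomy for the Weierstrass-type functions,
\emph{Invent. Math.}, {\bf 226}, (2021), 1057--1100.

\bibitem[RS24]{renshen2}
H. Ren and W. Shen.
The high-dimensional Weierstrass functions, preprint, (2024).

\bibitem[S18]{shen}
W. Shen.
Hausdorff dimension of the graphs of the classical Weierstrass functions,
\emph{Math. Z.}, {\bf 289}, (2018), 223--266.

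\bibitem[W25]{wu}
M. Wu.
Projection theorems with countably many exceptions and applications to the exact overlaps conjecture,
arXiv:2503.21923.

\bibitem[Z59]{zygmund}
A. Zygmund.
\emph{Trigonometric Series}, Vol. I, 2nd ed., Cambridge University Press, 1959.

\end{thebibliography}
\end{document}
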